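\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsthm,amssymb,amsmath,url}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Red}{Red}
\renewcommand{\L}{{\mathfrak L}}
\newcommand{\Pos}{{\mathfrak P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\U}{{\mathscr U}}
\newcommand{\C}{{\mathscr C}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}

\title[Lattices of reducts]{Algebraic lattices are reduct lattices of $\omega$-categorical structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The reducts of a countable $\omega$-categorical structure form an algebraic lattice with countably many compact elements. We prove that every such lattice occurs, and that every finite lattice occurs for a finitely bounded homogeneous structure. This determines the lattices of closed supergroups of oligomorphic permutation groups. The same construction determines which lattices are complete sublattices of the lattice of local clones above some oligomorphic group.
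\end{abstract}

\maketitle

\section{How complicated can a lattice of reducts be?}

Let $X$ be a countably infinite set. A permutation group on $X$ is \emph{closed} iff it is closed in $\Sym(X)$ under pointwise convergence, and \emph{oligomorphic} iff it has finitely many orbits on each $X^n$. A clone on $X$ is \emph{local} iff it is closed under pointwise convergence. A structure $\A$ on $X$ is $\omega$-categorical iff $\Aut(\A)$ is oligomorphic. A \emph{reduct} of $\A$ is a relational structure on $X$ whose relations are first-order definable in $\A$ without parameters. We identify interdefinable reducts and order them by definability, obtaining a lattice $\Red(\A)$. If $\A$ is $\omega$-categorical, then passing to automorphism groups is an anti-isomorphism from $\Red(\A)$ onto the lattice of closed groups containing $\Aut(\A)$; see \cite{BP11}.

Pinsker \cite{Pin07} proved that the clone lattice over an infinite set contains, as a complete sublattice, every algebraic lattice that its number of compact elements allows. He asked whether these lattices also appear as intervals. Sublattice theorems followed for local clones \cite{Pin10} and for transformation monoids \cite{PS13}. For abstract groups, T\r{u}ma \cite{Tum89} had represented every algebraic lattice as an interval of a subgroup lattice. These constructions do not give oligomorphic groups, and they do not control all closed groups above a given one.

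Lattices of reducts, on the other hand, have been studied mainly by classifying examples. The order of the rationals has five reducts \cite{Cam76}, as does the random graph; the Henson graphs have two \cite{Tho91}; the rationals with a constant have $116$ \cite{JZ08}. Random hypergraphs are treated in \cite{Tho96} and Henson digraphs in \cite{AK18}, and homogeneous structures with infinitely many reducts appear in \cite{BCS18}. Thomas \cite{Tho91} conjectured that $\Red(\A)$ is finite whenever $\A$ is homogeneous in a finite relational signature. We are not aware of an earlier general representation theorem.

We ask Pinsker's question in this setting, and for the entire lattice $\Red(\A)$ instead of one of its intervals. First-order definability is a finitary closure operator on the countable set of relations definable in $\A$, so $\Red(\A)$ is algebraic with countably many compact elements. There is no other restriction.

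\begin{thm}\label{THM:main}
The following are equivalent for a lattice $\L$.
\begin{enumerate}
\item $\L$ is algebraic and has at most countably many compact elements.
\item $\L\cong\Red(\A)$ for a countable $\omega$-categorical structure $\A$.
\item The dual of $\L$ is isomorphic to the lattice of all closed groups containing some oligomorphic group on $X$.
\item The dual of $\L$ is isomorphic to a complete sublattice of the lattice of local clones containing some oligomorphic group on $X$.
\end{enumerate}
In \textup{(2)}, $\A$ can be chosen homogeneous. If $\L$ is finite, then $\A$ can moreover be chosen to have a finite relational signature and to be finitely bounded.
\end{thm}

Thus Thomas's conjecture is equivalent to the statement that the reduct lattices of finitely homogeneous structures are exactly the finite lattices. The theorem also shows that the lattice of closed subgroups of $\Sym(X)$ is not dually atomic (cf.\ the open problems in \cite{BM16}).

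\begin{cor}\label{COR:maximal}
There is a closed oligomorphic group $G\neq\Sym(X)$ which is contained in no maximal closed proper subgroup of $\Sym(X)$.
\end{cor}
\begin{proof}
The chain $\{0\}\cup\{1/n:n\geq 1\}$ is a countable algebraic lattice without atoms. Apply (2) and let $G=\Aut(\A)$.
\end{proof}

Finite groups behave differently. An interval $[H,G]$ of subgroups is the congruence lattice of the $G$-set $G/H$, and by the recent negative solution of the finite lattice representation problem \cite{Ope26}, some finite lattice has no such representation with $G$ finite.

From \cite{Pin07} we take the plan of introducing one object for each compact element and one device for each inequality $p\leq q_1\vee q_2$. Our devices are forbidden configurations in the manner of Henson \cite{Hen72}. Such configurations were used to exclude reducts in \cite{Tho91,AK18}, and Lemma~\ref{LEM:canonical} is an instance of the method of canonical functions \cite{BP11,BPT13}. The main task is to show that no unintended reducts arise. We do this for all $\L$ at once, without listing the canonical functions.

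\subsection{Notation}
A \emph{hypergraph} $A$ is a set, also denoted by $A$, with a family $E(A)$ of finite subsets called \emph{edges}. We write $A[v]$ for the hypergraph induced on $v\subseteq A$; substructures and embeddings are always meant in the induced sense. If $B_1$ and $B_2$ induce the same hypergraph on their intersection, then their \emph{free amalgam} has vertex set $B_1\cup B_2$ and edge set $E(B_1)\cup E(B_2)$. \emph{Ordered} means equipped with an arbitrary linear order. A structure is \emph{finitely bounded} iff its class of finite substructures is described by finitely many forbidden substructures. A \emph{complete sublattice} is a nonempty subset closed under nonempty joins and meets. For Fra\"{\i}ss\'e's theorem we refer to \cite{Hod93}.

\section{Proof of the main theorem}

Let $\L$ satisfy (1), and let $\Pos$ be its set of nonzero compact elements. Call a possibly empty set $I\subseteq\Pos$ an \emph{ideal} iff $q_1,q_2\in I$, $p\in\Pos$ and $p\leq q_1\vee q_2$ imply $p\in I$. We use two known results.

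\begin{fact}[{see \cite{Gra78}}]\label{FACT:ideals}
The ideals, ordered by inclusion, form a lattice isomorphic to $\L$.
\end{fact}

\begin{fact}[Ne\v{s}et\v{r}il and R\"odl \cite{NR77,NR83}]\label{FACT:ramsey}
Consider a class of finite hypergraphs with edges of bounded size which is closed under isomorphism, substructures and free amalgams. For all ordered members $D,B$ and every $l\geq 1$ there is an ordered member $Z$ with the following property: for every colouring of the copies of $D$ in $Z$ with $l$ colours, there is a copy of $B$ in $Z$ in which all copies of $D$ have the same colour.
\end{fact}

Choose pairwise distinct integers $k_p\geq 5$ for $p\in\Pos$. From now on, every edge of a hypergraph has size $k_p$ for some $p$. We regard a hypergraph as a relational structure in which $R_p$ consists of the $k_p$-tuples enumerating an edge of size $k_p$.

The configurations that link these relations have to cover all pairs of points and still be locally sparse. A first moment argument provides them.

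\begin{lem}\label{LEM:design}
Let $k,k_1,k_2,m\geq 5$. There is a finite set $F$ with $|F|>m$ and a family of subsets called blocks, consisting of one \emph{special} block $x$ of size $k$ and of \emph{ordinary} blocks of sizes $k_1$ and $k_2$, such that:
\begin{itemize}
\item[(D1)] Any two points lie in a common ordinary block of size $k_1$, and in one of size $k_2$.
\item[(D2)] There is no nonempty $Y\subseteq F$ with $|Y|\leq m$ such that every point of $Y$ lies in two blocks which each meet $Y$ in at least five points. In particular, two blocks share at most four points.
\item[(D3)] If a permutation of $F$ maps every ordinary block into some block, then it maps $x$ onto itself.
\end{itemize}
\end{lem}
\begin{proof}
Let $F$ be the disjoint union of $x$ and a set $V$ of large size $n$. For every two-element set $\pi\subseteq F$ and every $i\in\{1,2\}$ we create ordinary blocks of size $k_i$: two of them if $\pi\subseteq V$, and one otherwise. Each is obtained by adding to $\pi$ a uniformly random $(k_i-2)$-element subset of $V\sm\pi$, and all choices are independent. Then (D1) holds. Until (D2) is established, blocks created at different steps count as different. Implied constants below depend only on $k,k_1,k_2,m$.

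Fix $Z\subseteq F$ with $5\leq|Z|\leq m$. For $j\leq 2$ there are $O(n^{2-j})$ pairs $\pi$ with $|\pi\cap Z|=j$, and a block created for such a pair contains $Z$ with probability $O(n^{j-|Z|})$. So the expected number of ordinary blocks containing $Z$ is $O(n^{2-|Z|})$.

Suppose that $Y$ violates (D2), and select two witnessing blocks for each of its points. Let $b_1,\ldots,b_l$ be the distinct ordinary blocks selected, so that $1\leq l\leq 2m$. Put $Z_i=b_i\cap Y$ and $y=|Y\cap V|$. Every point of $Y\cap V$ lies in two of the $Z_i$, whence $\sum_i|Z_i|\geq 2y$. For given $y$ there are $O(n^y)$ choices of $Y,Z_1,\ldots,Z_l$. By independence, the probability that distinct ordinary blocks $b_i\supseteq Z_i$ exist is $O(\prod_i n^{2-|Z_i|})$. Since $|Z_i|\geq 5$,
$$
y+\sum_{i}(2-|Z_i|)\ \leq\ y-\frac12\sum_i|Z_i|-\frac l2\ \leq\ -\frac12 .
$$
Thus (D2) fails with probability $O(n^{-1/2})$. Fix an outcome in which it holds. Five points common to two blocks would violate (D2), which gives its second assertion.

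Put $d=\binom{k_1-1}{4}+\binom{k_2-1}{4}$. A point of $V$ lies in at least $2(n-1)d$ five-element subsets of ordinary blocks. A point of $x$ lies in exactly $(n+k-1)d+\binom{k-1}{4}$ five-element subsets of blocks, which is fewer when $n$ is large. A permutation as in (D3) therefore cannot send a point of $V$ into $x$, and so it maps $x$ onto itself.
\end{proof}

A \emph{rule} is a quadruple $r=(p,q_1,q_2,\eps)$, where $p,q_1,q_2\in\Pos$ satisfy $p\leq q_1\vee q_2$ and $\eps\in\{+,-\}$. List the rules in a finite or infinite sequence. For each $r$ in turn, let $F_r$, with special block $x_r$, be given by Lemma~\ref{LEM:design} for the sizes $k_p,k_{q_1},k_{q_2}$ and for some $m\geq 5$ which is at least $|F_{r'}|$ for all earlier rules $r'$.

\begin{defn}
An \emph{instance} of $r=(p,q_1,q_2,\eps)$ in a hypergraph $A$ is an injection $\phi:F_r\to A$ which maps every ordinary block onto an edge. A $k_p$-element subset of $A$ \emph{conforms} to $r$ iff either $\eps=+$ and it is an edge, or $\eps=-$ and it is not an edge. We say that $A$ \emph{obeys} $r$ iff $\phi[x_r]$ conforms to $r$ for every instance $\phi$ of $r$ in $A$. Let $\K$ be the class of finite hypergraphs which obey all rules. A \emph{cell} is a member of $\K$ whose whole vertex set is an edge.
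\end{defn}

The class $\K$ is closed under substructures and contains all finite hypergraphs with at most one edge. By (D1), any two points in the image of an instance lie on a common edge. An instance in a free amalgam therefore lies in one of its two sides, so $\K$ is closed under free amalgams.

Let $\A$ be the Fra\"{\i}ss\'e limit of $\K$, with domain $X$. It is homogeneous and obeys all rules. Since the $k_p$ are distinct, there are only finitely many hypergraphs on a given finite set, so $\A$ is $\omega$-categorical. If $\L$ is finite, then the signature and the set of rules are finite, and $\A$ is finitely bounded.

\begin{lem}\label{LEM:decoration}
Let $r$ be a rule. For every block $b$ of $F_r$ let $A_b\in\K$ have vertex set $b$, and assume that $x_r$ conforms to $r$ in $A_{x_r}$. Let $A$ be the hypergraph on $F_r$ with edge set $\bigcup_b E(A_b)$. Then $A[b]=A_b$ for all $b$, and $A\in\K$.
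\end{lem}
\begin{proof}
The first assertion holds because edges have at least five points, while two blocks share at most four. Let $\phi$ be an instance of a rule $r'$ in $A$. Then $r'$ is not later than $r$, since otherwise $|F_{r'}|>|F_r|$. If $r'=r$, then $\phi$ is a permutation as in (D3), so $\phi[x_r]=x_r$ conforms to $r$.

Suppose that $r'$ is earlier than $r$, and let $Y$ be the image of $\phi$. By (D1) for $F_{r'}$, any two points of $Y$ lie on an edge contained in $Y$, and hence in a block of $F_r$ meeting $Y$ in at least five points. If $Y$ were not contained in a single block, then every point of $Y$ would lie in two such blocks, contrary to (D2). So $\phi$ is an instance in some $A_b$, and $A_b$ obeys $r'$.
\end{proof}

\begin{lem}\label{LEM:witness}
Let $r=(p,q_1,q_2,\eps)$ be a rule, let $a\subseteq X$ conform to $r$ in $\A$, and let $W_1,W_2$ be cells of sizes $k_{q_1},k_{q_2}$. There is an instance $\phi$ of $r$ in $\A$ with $\phi[x_r]=a$ such that the image of every ordinary block induces a copy of $W_1$ or $W_2$.

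Consequently, an injection $X\to X$ which preserves $R_{q_1}$ and $R_{q_2}$ preserves both $R_p$ and its complement.
\end{lem}
\begin{proof}
Apply Lemma~\ref{LEM:decoration} with a copy of $\A[a]$ on $x_r$ and copies of $W_1,W_2$ on the ordinary blocks. By homogeneity the result embeds into $\A$ with $x_r$ mapped onto $a$. If an injection $f$ preserves $R_{q_1}$ and $R_{q_2}$, then $f\circ\phi$ is again an instance, so $f[a]$ conforms to $r$. Now use both signs $\eps$.
\end{proof}

For $I\subseteq\Pos$ and a hypergraph $A$, let $A_I$ arise from $A$ by keeping only the edges of sizes $k_q$ with $q\in I$. The structure $\A_I$ is a reduct of $\A$.

\begin{lem}\label{LEM:homogeneous}
If $I$ is an ideal, then $\A_I$ is homogeneous, and $\Aut(\A_I)$ preserves $R_p$ iff $p\in I$.
\end{lem}
\begin{proof}
First, $A\in\K$ implies $A_I\in\K$. Indeed, an instance of $(p,q_1,q_2,\eps)$ in $A_I$ forces $q_1,q_2\in I$, hence $p\in I$, and then $A$ and $A_I$ have the same edges of size $k_p$.

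Let $f:a\to a'$ be an isomorphism between finite substructures of $\A_I$, and let $z\in X\sm a$. Let $B$ be the hypergraph on $a\cup\{z\}$ whose edges are those of $\A_I[a\cup\{z\}]$ together with the preimages under $f$ of the edges of $\A[a']$. Then $B[a]\cong\A[a']$ and $B_I=\A_I[a\cup\{z\}]$, so both belong to $\K$. An instance of $(p,q_1,q_2,\eps)$ in $B$ which avoids $z$ lies in $B[a]$. If it uses $z$, then by (D1) there are edges of sizes $k_{q_1}$ and $k_{q_2}$ through $z$. In that case $q_1,q_2,p\in I$, and the rule is obeyed because $B_I$ obeys it. Thus $B\in\K$, and $f$ extends to an embedding of $B$ into $\A$. This extension is a partial isomorphism of $\A_I$, so $\A_I$ is homogeneous by back and forth.

If $p\notin I$, take two $k_p$-element subsets of $X$, one inducing no edges and one whose only edge is the whole set. They induce isomorphic substructures of $\A_I$, so $\Aut(\A_I)$ does not preserve $R_p$. The converse is clear.
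\end{proof}

It remains to show that there are no other reducts. Fix a closed group $G\supseteq\Aut(\A)$. For $A,A'\in\K$ with the same vertex set, write $A\sim A'$ iff there are embeddings $f:A\to\A$ and $f':A'\to\A$ and some $g\in G$ with $f'=g\circ f$. By homogeneity, this does not depend on the choice of $f$ and $f'$. Hence $\sim$ is an equivalence relation, and it has the following two properties. If $A\sim A'$, then $A[v]\sim A'[v]$ for all $v$. If $B\in\K$ and $B[v]\sim C'$, then there is $B'\sim B$ with $B'[v]=C'$.

\begin{defn}
For a set $\U$ of isomorphism types of cells, let $\K_\U$ consist of the members of $\K$ that have no substructure with type in $\U$. Call $\U$ \emph{good} iff for every $A\in\K$ there is $A'\in\K_\U$ with $A'\sim A$ and $E(A')\subseteq E(A)$.
\end{defn}

The empty set is good. The union of a chain of good sets is good, because only finitely many types are relevant to a given $A$. Fix a maximal good set $\U$, and call the members of $\K_\U$ \emph{reduced}. They form a class closed under substructures and free amalgams, since a cell in a free amalgam lies in one of its sides.

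Call a reduced cell $C$ \emph{fragile} iff $C\sim C'$ for some $C'$ which is not a cell. The next three lemmas show that there are no fragile cells. Suppose that $C$ is one, with vertex set $c$, and order it. An \emph{extension} is an ordered reduced hypergraph having $C$ as an initial segment. Embeddings between extensions are required to preserve the order and to fix $c$ pointwise.

\begin{lem}\label{LEM:canonical}
One can assign to every extension $B$ a reduced hypergraph $B^*\sim B$ in which $c$ is not an edge, in such a way that every embedding $B_1\to B_2$ of extensions is also an embedding $B_1^*\to B_2^*$.
\end{lem}
\begin{proof}
Call $B'$ a \emph{candidate} for $B$ iff it is reduced, $B'\sim B$, and $c\notin E(B')$. Call it \emph{canonical} iff for each extension $D$, all embeddings $D\to B$ pull $B'$ back to the same hypergraph on $D$.

We claim that every extension $B$ has a canonical candidate. Apply Fact~\ref{FACT:ramsey} to the reduced hypergraphs with edges of size at most $|B|$, once for each of the finitely many extensions $D$ contained in $B$. This gives an ordered reduced $Z$ such that, whenever the copies of each $D$ in $Z$ are coloured by hypergraphs on the vertex set of $D$, there is a copy of $B$ in which the colour depends only on $D$.

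For every copy $\tilde C$ of the ordered cell $C$ in $Z$, choose a reduced $Z_{\tilde C}\sim Z$ in which the vertex set of $\tilde C$ is not an edge. This is possible: first use that $C$ is fragile, and then that $\U$ is good. The first $|c|$ points of a copy of $D$ form such a $\tilde C$. Colour that copy of $D$ by the hypergraph which $Z_{\tilde C}$ induces on it, transported to $D$. Now take a copy of $B$ as above, with initial segment $\tilde C$. The hypergraph which $Z_{\tilde C}$ induces on it is a canonical candidate for $B$.

Any finitely many extensions embed into a single one, namely a suitably ordered free amalgam of them over $C$. Pulling back a canonical candidate for the latter gives an assignment as required for these finitely many extensions. Each extension has only finitely many candidates, so the lemma follows by compactness.
\end{proof}

The map $B\mapsto B^*$ may alter many edges at once. We now extract from it an operation whose effects all contain one fixed set. A set of vertices is \emph{changed} by passing from one hypergraph to another iff it is an edge in exactly one of them.

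\begin{lem}\label{LEM:local}
There are an ordered reduced hypergraph $U$ and an initial segment $S$ of $U$, with vertex sets $u$ and $s$, such that the following holds. To every ordered reduced $A$ with initial segment $S$ one can assign, invariantly under order preserving isomorphisms, a reduced $A^\sigma\sim A$ so that:
\begin{itemize}
\item[(a)] Every set changed by $A\mapsto A^\sigma$ contains $s$.
\item[(b)] If $s\subseteq v\subseteq A$, then $A^\sigma[v]=A[v]^\sigma$.
\item[(c)] The set $u$ is changed by $U\mapsto U^\sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Let $v$ be a subset of an extension $B$. The \emph{root} of $v$ is the shortest initial segment of $v$ which contains $v\cap c$ and also contains $v\cap e$ for every edge $e$ of $B[c\cup v]$ with $e\not\subseteq v$.

The set $c$ is changed by $B\mapsto B^*$. Among all extensions $B$ and all sets $u$ changed by $B\mapsto B^*$, choose a pair with $|u\cap c|$ least, and subject to this with the root $s$ of $u$ as small as possible. By Lemma~\ref{LEM:canonical} we may assume that $B$ has vertex set $c\cup u$. Put $U=B[u]$, $S=B[s]$ and $B_0=B[c\cup s]$. By the definition of the root, $B$ is the free amalgam of $B_0$ and $U$ over $S$, and $B_0$ is an initial segment of $B$.

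Given $A$, let $\hat A$ be the free amalgam of $B_0$ and $A$ over $S$, ordered with $B_0$ first and $A\sm s$ after it in its given order. This is an extension. Let $A^\sigma$ be the hypergraph which $(\hat A)^*$ induces on the vertex set of $A$. Then $A^\sigma$ is reduced and $A^\sigma\sim A$. Property (c) holds since $\hat U=B$. Property (b) follows from Lemma~\ref{LEM:canonical}, since $\hat A[c\cup v]=\widehat{A[v]}$ when $v\supseteq s$.

To prove (a), let $v\subseteq A$ be changed. We have $v\cap c\subseteq s\cap c=u\cap c$, so equality holds by the choice of $u$. Let $e$ be an edge of $\hat A[c\cup v]$ with $e\not\subseteq v$. Then $e$ contains a point of $c\sm v=c\sm s$. This point lies outside $A$, so $e\subseteq B_0$ and $v\cap e\subseteq s$. Hence the root of $v$ is contained in the initial segment $v\cap s$ of $v$. By the choice of $u$ this root has at least $|s|$ elements, so $s\subseteq v$.
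\end{proof}

\begin{lem}\label{LEM:notFragile}
There are no fragile cells.
\end{lem}
\begin{proof}
Suppose there is one, and take $U,S,\sigma$ from Lemma~\ref{LEM:local}. We first show that $E(A^\sigma)\subseteq E(A)$ for all $A$.

Otherwise let $t\in E(A^\sigma)\sm E(A)$, say $|t|=k_q$. By (a) we have $s\subseteq t$. Put $T=A[t]$. Then $T$ is reduced and not a cell, whereas $W=T^\sigma$ is a reduced cell by (b). Consider the rule $r=(q,q,q,-)$, all of whose blocks have size $k_q$. Order $F_r$ so that $x_r$ comes first, and identify its first $|s|$ points with $s$. On each block which contains $s$, and in particular on $x_r$, place a copy of $T$ by the order preserving bijection. On every other block place a copy of $W$.

By Lemma~\ref{LEM:decoration}, the resulting hypergraph $Z$ belongs to $\K$ and induces the chosen copies on the blocks. Every edge lies within a block, so $Z$ is reduced. It has $S$ as an initial segment, so $Z^\sigma$ is defined. The blocks containing $s$ are edges of $Z^\sigma$ by (b). The other blocks are edges of $Z$, and they remain edges by (a). So the identity is an instance of $r$ in $Z^\sigma$ for which $x_r$ is an edge. This contradicts $Z^\sigma\in\K$.

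It now follows from (c) that $U$ is a cell and $U^\sigma$ is not. As $U$ is reduced, its type as an unordered hypergraph is not in $\U$. We show that $\U$ remains good when this type is added, contradicting maximality. Given $A\in\K$, choose a reduced $A'\sim A$ with $E(A')\subseteq E(A)$ and with as few edges as possible. Suppose that $A'$ contains a copy of $U$, and order $A'$ so that this copy, ordered like $U$, is an initial segment. Then $(A')^\sigma$ is reduced and equivalent to $A$. It has no new edges, and by (b) and (c) it has lost one. This contradicts the choice of $A'$, so $A'$ contains no copy of $U$.
\end{proof}

\begin{lem}\label{LEM:onto}
Let $I$ be the set of those $q\in\Pos$ for which there is a reduced cell of size $k_q$. Then $I$ is an ideal and $G=\Aut(\A_I)$.
\end{lem}
\begin{proof}
Let $q\in I$, and let $W$ be a reduced cell of size $k_q$. Let $g\in G$, and let $a$ be a $k_q$-element set which is not an edge of $\A$. By Lemma~\ref{LEM:witness} there is an instance $\phi$ of $r=(q,q,q,-)$ with $\phi[x_r]=a$ such that the images of all ordinary blocks induce copies of $W$. Since $W$ is not fragile, $g$ maps these images to edges. So $g\circ\phi$ is an instance of $r$, and $g[a]$ is not an edge. The same applies to $g^{-1}$, and therefore $G\subseteq\Aut(\A_I)$.

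If $q_1,q_2\in I$ and $p\leq q_1\vee q_2$, then $G$ preserves $R_p$ by Lemma~\ref{LEM:witness}. A cell of size $k_p$ is equivalent to a reduced hypergraph, which must then be a cell as well. Hence $p\in I$, and $I$ is an ideal.

Every $A\in\K$ is equivalent to a reduced $A'$. All edges of $A'$ have sizes $k_q$ with $q\in I$, and $G$ preserves these relations, so $A'=A_I$. Thus $A\sim A_I$ for all $A\in\K$. Now let $\alpha\in\Aut(\A_I)$ and let $a\subseteq X$ be finite. Put $A=\A[a]$, and let $B$ be the hypergraph on $a$ pulled back from $\A$ along $\alpha$. Then $A\sim A_I=B_I\sim B$, which means that some element of $G$ agrees with $\alpha$ on $a$. Since $G$ is closed, $\alpha\in G$.
\end{proof}

\begin{prop}\label{PROP:groups}
The map $I\mapsto\Aut(\A_I)$ is an anti-isomorphism from the lattice of ideals onto the lattice of closed groups containing $\Aut(\A)$.
\end{prop}
\begin{proof}
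By Lemma~\ref{LEM:homogeneous}, $\Aut(\A_I)\subseteq\Aut(\A_J)$ iff $J\subseteq I$. The map is onto by Lemma~\ref{LEM:onto}.
\end{proof}

For an ideal $I$, let $\C_I$ be the local clone generated by $\Aut(\A_I)$. As $\A_I$ is homogeneous, $\C_I$ consists of the operations $(y_1,\ldots,y_n)\mapsto f(y_i)$, where $f$ is a self-embedding of $\A_I$.

\begin{prop}\label{PROP:clones}
The map $I\mapsto\C_I$ is injective. It takes nonempty joins of ideals to meets of local clones, and nonempty meets to joins.
\end{prop}
\begin{proof}
The permutations in $\C_I$ form $\Aut(\A_I)$, so the map is injective. It reverses inclusions. Let $(I_j)$ be a nonempty family of ideals.

For an injection $f:X\to X$, the set of those $p$ for which $f$ preserves both $R_p$ and its complement is an ideal, by Lemma~\ref{LEM:witness}. So a common self-embedding of all $\A_{I_j}$ is a self-embedding of $\A_{\bigvee I_j}$. Hence $\bigcap_j\C_{I_j}=\C_{\bigvee I_j}$.

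A local clone containing all $\C_{I_j}$ contains the group generated by the groups $\Aut(\A_{I_j})$, and also its closure in $\Sym(X)$. By Proposition~\ref{PROP:groups} this closure is $\Aut(\A_{\bigcap I_j})$. Hence $\bigvee_j\C_{I_j}=\C_{\bigcap I_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
By Fact~\ref{FACT:ideals} and Propositions~\ref{PROP:groups} and~\ref{PROP:clones}, (1) implies (2), (3) and (4). The additional properties of $\A$ were noted when it was defined. We saw in the first section that (2) implies (1). Moreover (3) implies (2), because the closure of an oligomorphic group is the automorphism group of an $\omega$-categorical structure.

Assume (4). The local clones containing an oligomorphic group correspond, in an order reversing way, to those sets of its invariant relations which are closed under primitive positive definitions \cite{BN06}. There are only countably many invariant relations, so these sets form an algebraic lattice with countably many compact elements. A complete sublattice of such a lattice is again of this kind: for each compact element below its top, take the least member of the sublattice above it. These members are compact in the sublattice and generate it under joins. So (1) holds.
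\end{proof}

\section{Concluding remarks and outlook}

The signature of $\A$ has one symbol for each nonzero compact element of $\L$. It is therefore infinite whenever $\L$ is, and our examples do not decide Thomas's conjecture. They show that, apart from finiteness, there is no lattice-theoretic property to be found which all reduct lattices of finitely homogeneous structures share, unless every finite lattice has it.

For groups we have obtained the entire lattice above $\Aut(\A)$, but for local clones only a complete sublattice. The clones $\C_I$ do not form an interval when $\L$ is nontrivial. To see this, let $e:X\to X$ be an injection whose image contains no edge. The local clone generated by $e$ and $\Aut(\A)$ lies between $\C_\Pos$ and $\C_\emptyset$. It preserves none of the relations $R_p$ but all of their complements, so it is none of the $\C_I$. The interval question of \cite{Pin07} thus has two versions which the present method leaves open.

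\begin{prob}
Is every finite lattice an interval in the lattice of local clones containing some oligomorphic group? Is every finite lattice an interval in the clone lattice over some finite set?
\end{prob}

\end{document}
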